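\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,esint,enumerate,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand\nn{\boldsymbol{n}}
\newcommand\uu{\boldsymbol{u}}
\newcommand\vv{\boldsymbol{v}}
\newcommand\ww{\boldsymbol{w}}
\newcommand\yy{\boldsymbol{y}}
\newcommand\pp{\boldsymbol{p}}
\newcommand\cc{\boldsymbol{c}}
\newcommand\ba{\boldsymbol{a}}
\newcommand\hh{\boldsymbol{h}}
\newcommand\UU{\boldsymbol{U}}
\newcommand\YY{\boldsymbol{Y}}
\newcommand\pphi{\boldsymbol{\phi}}
\newcommand\xxi{\boldsymbol{\xi}}
\newcommand\nnu{\boldsymbol{\nu}}
\newcommand\R{\mathbb{R}}
\newcommand\Sp{\mathbb{S}^2}
\newcommand\eps{\varepsilon}
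\newcommand\loc{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Point defects in the Ericksen model of nematic liquid crystals:\\ Optimal regularity and classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
When the elastic constant $\kappa$ exceeds $1$, minimizers of the three-dimensional Ericksen energy are H\"older continuous and have isolated defects. We find the optimal H\"older exponent for every $\kappa>1$: It is the positive root $\beta$ of $\kappa\beta(\beta+1)=2$. For $\kappa\ge8/3$ we prove that every defect is a hedgehog, with a unique asymptotic profile. This is the counterpart for the Ericksen model of the theorem of Brezis, Coron, and Lieb. We also show that the classification fails for $\kappa$ near $1$, where minimizers can have defects of degree zero and of arbitrarily large degree. The main tool is a Hardy inequality for the director, with a constant that is sharp for $\kappa\ge 8/3$. As a consequence, we obtain the exact order at which piecewise affine finite elements can approximate minimizers near their defects.
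\end{abstract}

\maketitle

\section{Introduction}

\subsection{Defects in the Ericksen model}

In Ericksen's theory \cite{Eri91,Vir94}, a nematic liquid crystal in a domain $\Omega\subset\R^3$ is described by a unit director $\nn$ and a scalar degree of orientation $s$. In the one-constant approximation, equilibria minimize
\begin{equation}\label{eq:energy}
E[s,\nn]=\frac12\int_\Omega\big(\kappa|\nabla s|^2+s^2|\nabla\nn|^2\big)+\int_\Omega\psi(s),
\end{equation}
where $\kappa>0$ and $\psi$ is a double well potential. Defects are the zeros of $s$, and their nature depends on $\kappa$. Lines and walls occur for $\kappa\le1$, whereas minimizers with $s\ge0$ have only point defects for $\kappa>1$.

We study the regime $\kappa>1$ and ask which point defects occur and how singular they are. The model example is the \emph{hedgehog}
\begin{equation}\label{eq:hedgehog}
s=|x|^\beta,\qquad \nn=\frac{x}{|x|},\qquad\text{where}\quad \beta:=\frac{\sqrt{1+8/\kappa}-1}{2},\quad\text{i.e.,}\quad \kappa\beta(\beta+1)=2 .
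\end{equation}
Note that $0<\beta<1$, and that $\beta\le1/2$ if and only if $\kappa\ge8/3$.

\subsection{Earlier analysis and numerics}

For constant $s$, minimizers are harmonic maps into $\Sp$. Their singularities are isolated \cite{SU82}, and Brezis, Coron, and Lieb \cite{BCL86} proved that every tangent map is $x/|x|$ up to an orthogonal transformation. See \cite{BL26} for recent work on this map with unequal elastic constants.

For \eqref{eq:energy}, the existence theory is due to Ambrosio \cite{Amb90} and Lin \cite{Lin89,Lin91}. Lin viewed minimizers as harmonic maps into a cone, proved H\"older continuity for $\kappa>1$, and introduced a blow-up analysis based on Almgren's frequency. Hardt and Lin \cite{HL93} then showed that the defects are isolated. Later work concerns the line defects of the nonorientable model \cite{AHL17,Alp18}. To our knowledge, neither the optimal exponent nor the possible point defects have been determined. An obstacle is that the director of a tangent map is only a \emph{weighted} harmonic map $\Sp\to\Sp$, with a weight that is itself unknown. The description of harmonic spheres by rational functions, on which \cite{BCL86} rests, is thus unavailable.

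Finite element methods for \eqref{eq:energy} were developed by Nochetto, Walker, and Zhang \cite{NWZ17}, Walker \cite{Wal20}, and Nochetto, Ruggeri, and Yang \cite{NRY22}. They are justified by $\Gamma$-convergence in the energy space and are used to explore which defects the model produces. Such an analysis identifies neither the defects of the limit nor the accuracy that a given mesh permits.

\subsection{Contributions}

Our results hold with a potential $\psi$ and assume no symmetry.

\begin{enumerate}[$\bullet$]
\item \emph{Optimal regularity}. For every $\kappa>1$, no defect is more singular than the hedgehog. Minimizers are of class $C^{0,\beta}$, and this is sharp.

\item \emph{Classification}. For $\kappa\ge8/3$, every defect is a hedgehog. The amplitude and orientation are unique, and the profile is approached at an algebraic rate.

\item \emph{Other defects}. For $\kappa$ close to $1$, there are minimizing defects of degree zero and of any prescribed odd degree. Some lower bound on $\kappa$ is therefore necessary for the classification.

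\item \emph{Hardy inequality}. If $\psi=0$ and $\kappa\ge8/3$, then $\int|\nabla\nn|^2f^2\le8\int|\nabla f|^2$ for every minimizer. On a tangent map this bounds the energy of the director by $8\pi$, and a topological argument gives the opposite bound.

\item \emph{Finite elements}. The value $\kappa=8/3$ is exactly the threshold at which $H^2$-regularity, and with it first-order approximation in $H^1$, is lost.
\end{enumerate}

We do not find the smallest $\kappa$ for which the classification holds. In the range $1<\kappa<8/3$, we prove explicit bounds on the degree and the order of the defects instead.

Several ideas are borrowed. Averaging over a family of comparison maps is a device of Hardt, Kinderlehrer, and Lin \cite{HKL88}. Playing an upper bound for the energy of a tangent map against a lower bound goes back to \cite{BCL86,SU84}; see \cite{Li26} for a recent instance. The conformal balancing in Lemma~\ref{lem:order} is that of Hersch \cite{Her70} and El Soufi and Ilias \cite{EI86}. The passage from tangent maps to asymptotics follows the scheme of Allard and Almgren \cite{AA81}. Minimality of our examples is checked with Lin's null Lagrangian \cite{Lin87} and with the Hardy argument of J\"ager and Kaul \cite{JK83}.

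\subsection{Outline}

Section~\ref{sec:model} defines minimizers and tangent maps. Section~\ref{sec:results} states the main theorems, and Section~\ref{sec:fem} their consequences for finite elements. The proofs are collected in Section~\ref{sec:proofs}.

\subsection{General notation}

Throughout, $\kappa>1$ and $\beta$ is given by \eqref{eq:hedgehog}. We write $B_r(x)$ for balls in $\R^3$, $B_r:=B_r(0)$, and $\theta$ for points of $\Sp$. For functions on $\Sp$, the symbols $\nabla$, $\dv$, and $\Delta$ denote the spherical operators. Vector fields are in boldface, $\fint$ is the mean value, and $C$ is a generic constant.

\section{Problem formulation}\label{sec:model}

As in \cite{HL93,AHL17}, we consider states with $s\ge0$. These are determined by $\uu=s\nn$, since $s=|\uu|$. We set
\[
V:=|\nabla\nn|^2,\qquad F(\uu):=|\nabla\uu|^2+(\kappa-1)\big|\nabla|\uu|\big|^2 ,
\]
so that $F(\uu)=\kappa|\nabla s|^2+s^2V$ where $s>0$. Let $\psi\in C^2([0,\infty))$ satisfy $\psi'(0)=0$ and $|\psi''|\le\Lambda$. We subtract a constant to have $\psi(0)=0$. We call $\uu\in H^1_\loc(\Omega;\R^3)$ a \emph{minimizer}, or a \emph{$\Lambda$-minimizer}, if
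\[
\int_G\tfrac12F(\uu)+\psi(|\uu|)\le\int_G\tfrac12F(\vv)+\psi(|\vv|)
\quad\text{for all open }G\Subset\Omega\text{ and }\vv\in\uu+H^1_0(G;\R^3).
\]
Thus $0$-minimizers correspond to $\psi=0$. We always assume that $\Omega$ is connected and $\uu\not\equiv0$. The defect set is $\Sigma:=\{\uu=0\}$. Outside $\Sigma$, the Euler--Lagrange equations are
\begin{equation}\label{eq:EL}
\kappa\Delta s=Vs+\psi'(s),\qquad \dv(s^2\nabla\nn)+s^2V\nn=0,
\end{equation}
or, equivalently,
\begin{equation}\label{eq:ELu}
\Delta\uu+(1-\kappa^{-1})V\uu=\kappa^{-1}\psi'(s)\nn .
\end{equation}

A \emph{minimizing cone of order $\alpha>0$} is a $0$-minimizer $\UU$ in $\R^3$ of the form
\[
\UU(r\theta)=r^\alpha\sigma(\theta)\nn(\theta),\qquad\sigma>0,\quad|\nn|=1 .
\]
The functions $\sigma$ and $\nn$ are smooth, and \eqref{eq:EL} reduces to the following system on $\Sp$:
\begin{equation}\label{eq:sphere}
\kappa\Delta\sigma=(V-\lambda)\sigma,\qquad\dv(\sigma^2\nabla\nn)+\sigma^2V\nn=0,\qquad\lambda:=\kappa\alpha(\alpha+1).
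\end{equation}
Integrating the first equation shows that $\nn$ is not constant. We call \emph{hedgehogs} the maps $cR\hh$, where $c>0$, $R\in O(3)$, and $\hh(x):=|x|^{\beta-1}x$. They have $V=\lambda=2$ on $\Sp$.

The next proposition is due to Lin \cite{Lin89,Lin91} and Hardt and Lin \cite{HL93}. Since the potential is often omitted in the literature, we give a proof in Section~\ref{sec:blowup}. It takes from \cite{HL93} the following fact: \emph{For $\kappa>1$, the zeros of a $0$-minimizer in a three-dimensional domain are isolated}.

\begin{proposition}[tangent maps]\label{prop:tangent}
A minimizer $\uu$ is continuous, it is of class $C^2$ outside $\Sigma$, and $\Sigma$ is discrete. For $x_0\in\Sigma$, let $\mu(r)^2:=\fint_{\partial B_r(x_0)}|\uu|^2$. There exists $\alpha=\alpha(x_0)>0$ such that:
\begin{enumerate}[\rm(i)]
\item $0<\mu(r)\le Cr^\alpha$ for small $r$;
\item every sequence $r_j\to0$ has a subsequence along which $\uu(x_0+r_j\,\cdot)/\mu(r_j)$ converges in $C^2_\loc(\R^3\setminus\{0\})$ to a minimizing cone of order $\alpha$.
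\end{enumerate}
\end{proposition}

The limits in (ii) are the \emph{tangent maps} at $x_0$. We call $\alpha(x_0)$ the \emph{order} of the defect. Its \emph{degree} $\deg(x_0)$ is the degree of $\nn$ on small spheres around $x_0$.

\begin{remark}[the constrained Dirichlet problem]\label{rem:dirichlet}\rm
In \cite{NRY22}, the energy is minimized over $-1/2<s<1$, with $\uu$ and $s=g$ prescribed on a part of $\partial\Omega$. Suppose that $0<g\le1-\delta_0$ there, with $0<\delta_0\le 1/2$, and that $\psi$ is nondecreasing on $[1-\delta_0,1)$. Suppose also that $\psi(-s)\ge\psi(s)$ for $0\le s<1/2$, which is true for the potential in the experiments of \cite{NRY22}. Then every solution is a minimizer in our sense.

Indeed, replacing $(s,\nn)$ by $(\min\{|s|,1-\delta_0\},\operatorname{sign}(s)\nn)$ does not increase the energy, and decreases it unless $|s|\le1-\delta_0$. Multiply $\psi'$ by a nonnegative cutoff that equals $1$ on $[0,1-\delta_0]$ and vanishes near $1$. Truncation of competitors shows that $\uu$ is a minimizer for the resulting potential. Finally, the sign of $s$ is constant on the connected set $\Omega\setminus\Sigma$, so $s=|\uu|$.
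\end{remark}

\section{Regularity and classification of defects}\label{sec:results}

Our first theorem covers the whole range $\kappa>1$.

\begin{theorem}[optimal regularity]\label{thm:regularity}
Every defect $x_0$ of a minimizer satisfies $\alpha(x_0)\ge\beta$, and
\begin{equation}\label{eq:pointwise}
|\nabla^js(x)|+|\nabla^j\uu(x)|\le C|x-x_0|^{\beta-j}\qquad\text{for }j=0,1,2\text{ and }x\text{ near }x_0 .
\end{equation}
In particular, $s$ and $\uu$ belong to $C^{0,\beta}_\loc\cap W^{2,p}_\loc$ for all $p<3/(2-\beta)$. Hedgehogs are $0$-minimizers, so neither exponent can be improved.
\end{theorem}

The second theorem describes the defects themselves.

\begin{theorem}[classification]\label{thm:classification}
Let $x_0$ be a defect of a minimizer.
\begin{enumerate}[\rm(i)]
\item If $\kappa\ge8/3$, then $\alpha(x_0)=\beta$.
\item If $\kappa>1$ and $\alpha(x_0)=\beta$, then there exist unique $c>0$ and $R\in O(3)$ such that
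\begin{equation}\label{eq:expansion}
\big|\nabla^j\big(\uu(x_0+x)-cR\hh(x)\big)\big|\le C|x|^{\beta+\gamma-j}\qquad\text{for }j=0,1\text{ and small }x,
\end{equation}
where $\gamma>0$ depends only on $\kappa$.
\end{enumerate}
\end{theorem}

Thus, for $\kappa\ge8/3$, every defect has degree $\pm1$, and
\[
s(x_0+x)=c|x|^\beta\big(1+O(|x|^\gamma)\big),\qquad\nn(x_0+x)=R\frac{x}{|x|}+O(|x|^\gamma).
\]
For smaller $\kappa$ we have the following.

\begin{theorem}[defects for small $\kappa$]\label{thm:small}
\
\begin{enumerate}[\rm(i)]
\item If $1<\kappa<8/3$, then every defect of a minimizer satisfies
\[
2\le\kappa\alpha(\alpha+1)\le\frac1{2\beta(1-\beta)},\qquad|\deg(x_0)|\le\frac1{4\beta(1-\beta)} .
\]
\item For every integer $\ell\ge2$ there exists $\kappa_\ell>1$ with the following property. For $1<\kappa<\kappa_\ell$, there is a minimizing cone whose degree is $\pm\ell$ if $\ell$ is odd and $0$ if $\ell$ is even. Its order tends to $\ell$ as $\kappa\to1$.
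\end{enumerate}
\end{theorem}

Part (i) excludes defects with $|\deg(x_0)|\ge2$ for all $\kappa\ge1.27$. For the value $\kappa=2$ used in \cite{NRY22}, it gives $0.618<\alpha<0.645$. The upper bounds in Theorems~\ref{thm:classification} and~\ref{thm:small} come from one inequality.

\begin{theorem}[Hardy inequality for the director]\label{thm:hardy}
Let $\uu$ be a $0$-minimizer. Then, for all $f\in C_c^\infty(\Omega\setminus\Sigma)$,
\begin{equation}\label{eq:hardy}
\int_\Omega|\nabla\nn|^2f^2\le C_\kappa\int_\Omega|\nabla f|^2,
\qquad
C_\kappa:=\begin{cases}8&\text{if }\kappa\ge8/3,\\[2pt] \dfrac2{\beta(1-\beta)}&\text{if }1<\kappa\le8/3.\end{cases}
\end{equation}
\end{theorem}

For a hedgehog, $|\nabla\nn|^2=2/|x|^2$, so the constant $8$ is sharp by the classical Hardy inequality. For $\kappa\le8/3$ the proof uses only small perturbations of $\uu$. For $\kappa>8/3$ it uses perturbations of all sizes.

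\section{Consequences for finite element methods}\label{sec:fem}

Under the assumptions of \cite[Corollary~3.2]{NRY22}, cluster points of discrete global minimizers minimize \eqref{eq:energy}. In the setting of Remark~\ref{rem:dirichlet}, the theorems above describe their interior defects. They also determine how well minimizers can be resolved.

Let $\Omega'\Subset\Omega$ be a polytope with a quasi-uniform, shape-regular family of simplicial meshes of size $h\le1/2$. Let $I_h$ be the nodal interpolant onto continuous piecewise affine functions.

\begin{corollary}[order of approximation]\label{cor:fem}
Every minimizer satisfies
\[
\|s-I_hs\|_{H^1(\Omega')}+\|\uu-I_h\uu\|_{H^1(\Omega')}\le C\begin{cases}h&\text{if }1<\kappa<8/3,\\ h|\log h|^{1/2}&\text{if }\kappa=8/3,\\ h^{1/2+\beta}&\text{if }\kappa>8/3.\end{cases}
\]
If $\kappa\ge8/3$ and $\Omega'$ has a defect in its interior, then $\uu\notin H^2(\Omega')$. Moreover, for small $h$, every piecewise affine $\vv_h$ satisfies $\|\uu-\vv_h\|_{H^1(\Omega')}\ge C^{-1}h^{1/2+\beta}$.
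\end{corollary}

This is a statement about best approximation. We do not claim that the discrete minimizers of a particular scheme attain these rates.

\section{Proofs}\label{sec:proofs}

\subsection{Tangent maps}\label{sec:blowup}

If $\uu$ is a $\Lambda$-minimizer, then $\uu(x_0+r\,\cdot)/A$ is an $r^2\Lambda$-minimizer for all $r,A>0$. We use this scaling without further mention.

\begin{proof}[\bf Proof of Proposition~\ref{prop:tangent}]
The proof has four steps.

\medskip\emph{Step 1: Variational identities.}
The competitors $(1+t\eta)\uu$, with $\eta\in C_c^\infty(\Omega)$, give
\begin{equation}\label{eq:outer}
\tfrac\kappa2\Delta s^2=F(\uu)+s\psi'(s)
\end{equation}
in the sense of distributions. Hence $\Delta s^2\ge-2\Lambda s^2$, and $s$ is locally bounded in terms of its $L^2$-norm. Domain variations give, for a.e.\ $r$,
\begin{equation}\label{eq:inner}
\int_{B_r}\big(F+6\psi\big)=r\int_{\partial B_r}\big(F+2\psi-2F_r\big),\qquad F_r:=|\partial_r\uu|^2+(\kappa-1)|\partial_rs|^2 .
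\end{equation}

\emph{Step 2: Compactness.}
Let $\uu_j=\cc_j+\vv_j$ be $\Lambda_j$-minimizers in $B_1$, where $\cc_j\in\R^3$, $\vv_j\rightharpoonup\vv$ in $H^1(B_1)$, and $\Lambda_j(1+|\cc_j|)\to0$. Assume that either $\cc_j=0$, or $|\cc_j|\to\infty$ and $\cc_j/|\cc_j|\to\nnu$. Set $F_\infty:=F$ in the first case, and $F_\infty(\ww):=|\nabla\ww|^2+(\kappa-1)|\nabla(\nnu\cdot\ww)|^2$ in the second. We claim that $\vv$ locally minimizes $\int F_\infty$ and that $\vv_j\to\vv$ in $H^1_\loc$.

For fixed $\ww\in H^1$, we have $F(\cc_j+\ww)\to F_\infty(\ww)$ in $L^1$. The functions $|\uu_j|-|\cc_j|$ converge weakly in $H^1$ to $|\vv|$ or $\nnu\cdot\vv$, so each of the two terms of $F$ is lower semicontinuous along the sequence. The potentials are negligible, since
\[
\big|\psi_j(|\cc_j+\ww|)-\psi_j(|\cc_j|)\big|\le\Lambda_j(|\cc_j|+|\ww|)|\ww| .
\]
Let $\omega$ be a weak limit of the measures $|\nabla\vv_j|^2dx$. Let $\ww=\vv$ outside $B_\rho$, where $\omega(\partial B_\rho)=0$, and let $\rho<\rho'<1$. Compare $\uu_j$ with $\cc_j+\ww+\eta(\vv_j-\vv)$, where the cutoff $\eta$ vanishes in $B_\rho$ and equals $1$ outside $B_{\rho'}$. This gives
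\[
\limsup_{j\to\infty}\int_{B_\rho}F(\uu_j)\le\int_{B_\rho}F_\infty(\ww)+C\omega\big(\overline{B_{\rho'}}\setminus B_\rho\big).
\]
Letting $\rho'\to\rho$ proves minimality, and the choice $\ww=\vv$ proves strong convergence.

\medskip\emph{Step 3: Uniform regularity.}
Let $\Theta(r):=r^{-1}\int_{B_r}F(\uu)$. We claim that there is $K\ge2$ with the following property. If $\uu$ is a $\Lambda$-minimizer in $B_1$ with $\Lambda\le1/K$ and $|\uu|\le S$, then
\[
\Theta(\rho)\le\tfrac12\Theta(1)+(K\Lambda S)^2\qquad\text{for some }\rho\in[1/K,1/2].
\]
Otherwise, take a counterexample $\uu_j$ for each $K=j$, normalized so that $\Theta_j(1)=1$. As $\Theta_j(1/2)\le2$, we have $\Lambda_jS_j\to0$. Along a subsequence, Step~2 applies with $\cc_j=0$ or with $\cc_j=\fint_{B_1}\uu_j$. The limit satisfies $\rho^{-1}\int_{B_\rho}F_\infty(\vv)\ge1/2$ for all $\rho\le1/2$. In the second case $\vv$ is harmonic, so this is impossible. In the first case, \eqref{eq:outer} shows that $F(\vv)$ is the Laplacian of a locally bounded function. Hence $\int_{B_{1/2}}F(\vv)/|x|<\infty$, again a contradiction.

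Iterating the claim gives $\Theta(r)\le Cr^{2\gamma_0}$ with $2\gamma_0=\log2/\log K$, around every interior point. By Morrey's lemma, minimizers satisfy interior $C^{0,\gamma_0}$-estimates that depend only on $\kappa$ and on bounds for $\Lambda$ and the $H^1$-norm. Outside $\Sigma$, \eqref{eq:ELu} is a diagonal system with quadratic growth. Its H\"older continuous solutions satisfy interior $C^{2,1/2}$-estimates \cite[Chapter~VI]{Gia83}. Thus, for $\cc_j=0$, the convergence in Step~2 is locally uniform, and it holds in $C^2_\loc(\{\vv\ne0\})$.

\medskip\emph{Step 4: Frequency.}
Let $x_0=0$ and, using \eqref{eq:outer}, set
\[
H(r):=\kappa\int_{\partial B_r}s^2,\qquad D(r):=\int_{B_r}\big(F+s\psi'(s)\big)=\kappa\int_{\partial B_r}s\,\partial_rs,\qquad N:=\frac{rD}H .
\]
Then $H'=2H/r+2D$. For small $r$, the inequality $\int_{B_r}s^2\le Cr^2\int_{B_r}F+CrH$ implies
\[
\int_{B_r}F\le2D+C\Lambda rH,\qquad\int_{B_r}s^2\le Cr(rD+H),\qquad rD\ge-H/2 .
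\]
In particular, $H(r)=0$ only if $\uu=0$ in $B_r$. Where $H>0$, identity \eqref{eq:inner} yields
\begin{equation}\label{eq:frequency}
N'=\frac{2r}{H^2}\Big(H\int_{\partial B_r}F_r-D^2\Big)+O(\Lambda r)(1+N),\qquad\Big(\log\frac H{r^2}\Big)'=\frac{2N}r .
\end{equation}
The first bracket is nonnegative by the Cauchy--Schwarz inequality, so $e^{C\Lambda r^2}(1+N)$ is nondecreasing. It follows that if $H$ is positive at one small radius, it is positive at all smaller ones. This holds for every center. Since $\Omega$ is connected and $\uu\not\equiv0$, we conclude that $H>0$.

Hence $\alpha:=N(0+)$ exists and $N\ge\alpha-Cr^2$, which gives the bound in (i). By \eqref{eq:frequency}, the maps $\uu(r_j\,\cdot)/\mu(r_j)$ are bounded in $H^1(B_L)$ for every $L$. By Steps~2--3, a subsequence converges to a nonzero $0$-minimizer $\UU$ with $\UU(0)=0$ and $N\equiv\alpha$. Equality in the Cauchy--Schwarz inequality gives $r\partial_r\UU=\alpha\UU$, and $\alpha>0$ because $\UU$ is continuous. By \cite{HL93}, $\UU$ vanishes only at the origin. This proves (ii), which in turn shows that $x_0$ is an isolated zero.
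\end{proof}

\subsection{The Hardy inequality}

The competitors below are modeled on translations of the hedgehog. Indeed, $\hh(x-\pp)=|x|^\beta\,\hh(x/|x|-\pp/|x|)$. We replace $|x|^\beta$ and $x/|x|$ by $s$ and $\nn$, replace the length $1/|x|$ by an arbitrary function, and average over the direction $\pp$.

\begin{proof}[\bf Proof of Theorem~\ref{thm:hardy}]
We proceed in four steps.

\medskip\emph{Step 1: Competitors.}
Let $\varphi\ge0$ be Lipschitz with compact support in $\Omega\setminus\Sigma$. For $\pp\in\Sp$, set
\[
\yy:=\nn-\varphi\pp,\qquad\varrho:=|\yy|,\qquad\vv_{\pp}:=s\,\hh(\yy)=s\varrho^{\beta-1}\yy .
\]
The variable $z:=\nn\cdot\pp$ is uniformly distributed on $[-1,1]$, and $\varrho^2=1-2\varphi z+\varphi^2$. Denoting the mean over $\pp$ by $\langle\cdot\rangle$, we define three functions of $\varphi$:
\[
M:=\langle\varrho^{2\beta}\rangle,\qquad P:=\langle\varrho^{2\beta-2}\rangle=\frac{(1+\varphi)^{2\beta}-|1-\varphi|^{2\beta}}{4\beta\varphi},\qquad Q:=\langle z\varrho^{2\beta-2}\rangle .
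\]
Since $P$ is bounded, $\varrho^{2\beta-2}$ is integrable on the support of $\varphi$ for a.e.\ $\pp$. For such $\pp$, regularizing $\hh$ at the origin shows that $\vv_{\pp}\in H^1_\loc$ and that the chain rule holds. Thus $\vv_{\pp}$ is a competitor.

Let $g:=\varrho^\beta$. Testing $\kappa\Delta s=Vs$ with $s(g^2-1)$ gives
\[
\kappa\int\big(|\nabla(sg)|^2-|\nabla s|^2\big)=\int s^2\big(\kappa|\nabla g|^2-(g^2-1)V\big).
\]
Also, $\varrho^2|\nabla(\yy/\varrho)|^2=|\nabla\yy|^2-|\nabla\varrho|^2$ and $1-\kappa\beta^2=\frac{1-\beta}{1+\beta}$. Minimality therefore yields
\begin{equation}\label{eq:excess}
0\le\int\big(F(\vv_{\pp})-F(\uu)\big)=\int s^2\Big[\varrho^{2\beta-2}\Big(|\nabla\yy|^2-\frac{1-\beta}{1+\beta}|\nabla\varrho|^2\Big)-\varrho^{2\beta}V\Big].
\end{equation}

\emph{Step 2: Averaging over directions.}
With $\nabla z=(\nabla\nn)^\top\pp$, we have
\[
|\nabla\yy|^2=V+|\nabla\varphi|^2-2\nabla\varphi\cdot\nabla z,\qquad\varrho\nabla\varrho=(\varphi-z)\nabla\varphi-\varphi\nabla z .
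\]
At a fixed point, average first over the circle of those $\pp$ with a given value of $z$. Terms linear in $\nabla z$ drop out, and $|\nabla z|^2$ becomes $(1-z^2)V/2$. Next, use $(\varphi-z)^2=\varrho^2-(1-z^2)$, $M-P=\varphi^2P-2\varphi Q$, and
\[
\langle(1-z^2)\varrho^{2\beta-4}\rangle=\frac Q{(1-\beta)\varphi},
\]
which follows by integrating by parts in $z$. The mean of \eqref{eq:excess} becomes
\begin{equation}\label{eq:averaged}
\int s^2\,b(\varphi)\,V\le\int s^2a(\varphi)|\nabla\varphi|^2,
\end{equation}
where
\[
a=\frac{2\beta P+Q/\varphi}{1+\beta}>0,\qquad b=\varphi^2P-2\varphi Q+\frac{\varphi Q}{2(1+\beta)} .
\]
As $\varphi\to0$, we have $P\to1$ and $Q/\varphi\to2(1-\beta)/3$. Hence
\begin{equation}\label{eq:smallphi}
a\to a_0:=\frac{2(1+2\beta)}{3(1+\beta)},\qquad\frac b{\varphi^2}\to\beta a_0 .
\end{equation}
As $\varphi\to\infty$, both $\varphi^2a$ and $b$ are $O(\varphi^{2\beta})$.

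\medskip\emph{Step 3: Averaging over amplitudes.}
We claim that, for all $\chi\in C_c^\infty(\Omega\setminus\Sigma)$,
\begin{equation}\label{eq:weighted}
c_\kappa\int s^2\chi^2V\le\int s^2|\nabla\chi|^2,\qquad c_\kappa:=\begin{cases}\beta&\text{if }\beta\ge1/2,\\(1+2\beta)^2/8&\text{if }\beta<1/2.\end{cases}
\end{equation}
If $\beta\ge1/2$, take $\varphi=\tau|\chi|$ in \eqref{eq:averaged}, divide by $\tau^2$, let $\tau\to0$, and use \eqref{eq:smallphi}.

If $\beta<1/2$, let $q:=1+2\beta\in(1,2)$. Take $\varphi=\tau|\chi|^{2/q}$ in \eqref{eq:averaged}, multiply by $\tau^{-1-q}$, and integrate over $\tau>0$. This gives
\[
B\int s^2\chi^2V\le\frac{4A}{q^2}\int s^2|\nabla\chi|^2,\qquad A:=\int_0^\infty a\,\varphi^{1-q}\,d\varphi,\quad B:=\int_0^\infty b\,\varphi^{-1-q}\,d\varphi .
\]
Both integrals converge absolutely, because $2\beta<q<2$, and $A>0$. It remains to show that $A=2B$. The function $M$ is the spherical mean of $x\mapsto|\nn-x|^{2\beta}$, whence
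\[
M'=2\beta(\varphi P-Q),\qquad M''+2M'/\varphi=2\beta(2\beta+1)P .
\]
Consequently,
\[
\varphi^{-1-q}(\varphi^2a-2b)=\frac{2\varphi^{-2\beta}}{1+\beta}\Big(2(1+\beta)\frac Q\varphi-P\Big)=\frac{(\varphi^{-2\beta}M')'}{\beta(1+\beta)} .
\]
The function $\varphi^{-2\beta}M'$ is $O(\varphi^{1-2\beta})$ at $0$ and $O(\varphi^{-1})$ at infinity. Hence $A=2B$, and \eqref{eq:weighted} follows.

\medskip\emph{Step 4: Removing the weight.}
For $\chi=f/s$, the equation $\kappa\Delta s=Vs$ gives
\[
\int s^2|\nabla\chi|^2=\int\big(|\nabla f|^2+\kappa^{-1}Vf^2\big).
\]
Since $\kappa^{-1}=\beta(\beta+1)/2$, we have $c_\kappa-\kappa^{-1}=1/C_\kappa$ in both cases. This proves \eqref{eq:hardy}.
\end{proof}

\subsection{Minimizing cones}

Let $\UU$ be a minimizing cone. Apply \eqref{eq:hardy} to $r^{-1/2}\zeta(\eps\log r)f(\theta)$, with $0\ne\zeta\in C_c^\infty(\R)$, and let $\eps\to0$. We obtain
\begin{equation}\label{eq:hardysphere}
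\int_{\Sp}Vf^2\le C_\kappa\int_{\Sp}\big(|\nabla f|^2+\tfrac14f^2\big)\qquad\text{for all }f\in C^\infty(\Sp).
\end{equation}
In particular, $\int_{\Sp}V\le\pi C_\kappa$. The next lemma gives a bound in the other direction, even if the degree is zero. Let $J$ be the Jacobian of $\nn:\Sp\to\Sp$. Recall that $2|J|\le V$, with equality exactly where $\nn$ is weakly conformal.

\begin{lemma}[area covered by the director]\label{lem:area}
Every minimizing cone satisfies $\int_{\Sp}|J|\ge4\pi$.
\end{lemma}

\begin{proof}
We first show that, for every $\pp\in\Sp$, the image of $\nn$ contains $\pp$ or $-\pp$. Suppose not, and choose coordinates with $\pp=(0,0,1)$. Since $\Sp$ is simply connected, $n_1+in_2=\rho e^{i\phi}$ with smooth real functions $\rho>0$ and $\phi$. By \eqref{eq:sphere},
\[
\dv(\sigma^2\rho^2\nabla\phi)=\dv\big(\sigma^2(n_1\nabla n_2-n_2\nabla n_1)\big)=0,
\]
so $\phi$ is constant. After a rotation, $n_1=\rho>0$. Integrating the equation for $n_1$ gives $\int\sigma^2Vn_1=0$. Thus $\nn$ is constant, a contradiction.

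For a.e.\ $\pp$, both $\pp$ and $-\pp$ are regular values. The number of preimages of each is congruent to the degree modulo $2$. Hence $\#\nn^{-1}(\{\pp,-\pp\})$ is even. It is also positive, so it is at least $2$. The area formula now gives $2\int|J|\ge2\cdot4\pi$.
\end{proof}

\begin{proposition}[cones for $\kappa\ge8/3$]\label{prop:cones}
If $\kappa\ge8/3$, every minimizing cone is a hedgehog.
\end{proposition}

\begin{proof}
Lemma~\ref{lem:area} and \eqref{eq:hardysphere} give
\[
8\pi\le2\int_{\Sp}|J|\le\int_{\Sp}V\le8\pi .
\]
Thus $f=1$ attains equality in \eqref{eq:hardysphere}, and the first variation at $f=1$ shows that $V\equiv2$. Moreover, $2|J|\equiv V$. So $\nn$ is a local isometry of $\Sp$, that is, $\nn(\theta)=R\theta$ with $R\in O(3)$. Finally, $\kappa\Delta\sigma=(2-\lambda)\sigma$ with $\sigma>0$ forces $\lambda=2$ and $\sigma$ constant.
\end{proof}

For smaller $\kappa$ we bound the order from below by a different argument. It uses only \eqref{eq:sphere}, and its range overlaps that of Proposition~\ref{prop:cones}.

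\begin{lemma}[least order]\label{lem:order}
If $1<\kappa\le4$, every minimizing cone satisfies $\lambda\ge2$, with equality only for hedgehogs.
\end{lemma}

\begin{proof}
\emph{Step 1: Balancing.}
For $\ba\in\R^3$ with $|\ba|<1$, consider the M\"obius transformation of $\Sp$
\[
\Phi_{\ba}(\nnu):=\frac1{1+\ba\cdot\nnu}\Big(\sqrt{1-|\ba|^2}\,\nnu+\ba+\frac{(\ba\cdot\nnu)\,\ba}{1+\sqrt{1-|\ba|^2}}\Big).
\]
Its conformal factor is $\sqrt{1-|\ba|^2}/(1+\ba\cdot\nnu)$. Set
\[
t:=2/\kappa,\qquad z:=\ba\cdot\nn,\qquad g:=(1+z)^t,\qquad\vv:=\sigma g\,\Phi_{\ba}(\nn).
\]
The map $\ba\mapsto\int_{\Sp}\vv$ extends continuously to $|\ba|=1$, where it equals $\ba\int\sigma g$. This is a positive multiple of $\ba$, because $\nn$ is not constant. By Brouwer's theorem, we may fix $\ba$ with $|\ba|<1$ and $\int\vv=0$. Then the Poincar\'e inequality on $\Sp$ gives
\[
\mathcal D:=\int_{\Sp}\big(|\nabla\vv|^2-2|\vv|^2\big)\ge0 .
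\]

\emph{Step 2: An identity.}
We have $|\vv|=\sigma g$ and
\[
|\nabla\vv|^2=|\nabla(\sigma g)|^2+\sigma^2(1+z)^{2t-2}(1-|\ba|^2)V .
\]
Test the equations in \eqref{eq:sphere} with $\sigma g^2$ and $2(1+z)^{2t-1}\ba$, respectively. This gives
\begin{align*}
\kappa\int|\nabla(\sigma g)|^2&=\lambda\int|\vv|^2+\int\sigma^2(1+z)^{2t-2}\big[\kappa t^2|\nabla z|^2-(1+z)^2V\big],\\
0&=\int\sigma^2(1+z)^{2t-2}\big[(2-4t)|\nabla z|^2+2z(1+z)V\big].
\end{align*}
Adding the three relations and using $\kappa t^2+2-4t=2-4/\kappa$, we arrive at
\begin{multline}\label{eq:identity}
\mathcal D+(\kappa-1)\int\big|\nabla|\vv|\big|^2+(2-\lambda)\int|\vv|^2\\
=\int\sigma^2(1+z)^{2t-2}\Big[\Big(2-\frac4\kappa\Big)|\nabla z|^2-(|\ba|^2-z^2)V\Big].
\end{multline}
Now $|\nabla z|^2\le(|\ba|^2-z^2)V$, and $2-4/\kappa\le1$ for $\kappa\le4$. The right-hand side is therefore nonpositive, whence $\lambda\ge2$.

\medskip\emph{Step 3: Equality.}
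If $\lambda=2$, all terms in \eqref{eq:identity} vanish. Then $\vv$ is a linear function of $\theta$ with constant modulus, so $\Phi_{\ba}(\nn)=R\theta$ with $R\in O(3)$. In particular, $\nn$ is a conformal diffeomorphism, and $|\nabla z|^2=(|\ba|^2-z^2)V/2$. The bracket in \eqref{eq:identity} thus equals $-(2/\kappa)(|\ba|^2-z^2)V$, which forces $\ba=0$. Hence $\sigma\nn=\vv=cR\theta$.
\end{proof}

Together, Proposition~\ref{prop:cones} and Lemma~\ref{lem:order} show that, for every $\kappa>1$,
\begin{equation}\label{eq:least}
\text{every minimizing cone has order }\alpha\ge\beta,\text{ with equality only for hedgehogs.}
\end{equation}

\begin{proof}[\bf Proof of Theorem~\ref{thm:small}{\rm(i)}]
Consider a tangent map. The lower bound is \eqref{eq:least}. Dividing the first equation in \eqref{eq:sphere} by $\sigma$ and integrating gives
\[
4\pi\lambda=\int V-\kappa\int|\nabla\log\sigma|^2\le\pi C_\kappa .
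\]
Similarly, $8\pi|\deg(x_0)|\le2\int|J|\le\int V\le\pi C_\kappa$.
\end{proof}

\subsection{Asymptotics at a hedgehog}

\begin{proof}[\bf Proof of Theorem~\ref{thm:classification}]
Part (i) follows from Propositions~\ref{prop:tangent} and~\ref{prop:cones}. For (ii), let $x_0=0$ and $\alpha(0)=\beta$. By \eqref{eq:least}, every tangent map is a hedgehog. By \eqref{eq:ELu}, the map $\vv(t,\theta):=e^{\beta t}\uu(e^{-t}\theta)$ solves, for large $t$,
\begin{equation}\label{eq:cylinder}
\partial_t^2\vv-(2\beta+1)\partial_t\vv+\Delta\vv+\beta(\beta+1)\vv+(1-\kappa^{-1})\big(|\partial_t\nn|^2+|\nabla\nn|^2\big)\vv=f\vv,
\end{equation}
where $\nn=\vv/|\vv|$ and $|f|\le\Lambda e^{-2t}$. This equation is invariant under the group $\mathcal G:=\{cR:c>0,\ R\in O(3)\}$ acting on the values of $\vv$.

\medskip\emph{Step 1: Linearization.}
Write a perturbation of the solution $\vv=\theta$ as $\pphi=w\theta+\xxi$, with $\xxi$ tangent to $\Sp$. For $f=0$, the linearization of \eqref{eq:cylinder} is
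\begin{equation}\label{eq:linear}
\partial_t^2\pphi-(2\beta+1)\partial_t\pphi+\mathcal J\pphi=0,\qquad\mathcal J\pphi:=\Big(\Delta w-\frac2\kappa\dv\xxi\Big)\theta+\Delta_H\xxi+2\xxi+2\nabla w .
\end{equation}
Here $\Delta_H$ is the Hodge Laplacian, with the sign for which $\Delta_H\nabla=\nabla\Delta$. The operator $\mathcal J$ is elliptic, and it is self-adjoint for the norm $\int(\kappa w^2+|\xxi|^2)$.

Let $Y$ be a spherical harmonic of degree $\ell\ge1$, and let $\lambda_\ell=\ell(\ell+1)$. On $\nabla^\perp Y$, the operator $\mathcal J$ acts as multiplication by $2-\lambda_\ell$. On the span of $Y\theta$ and $\nabla Y$, it has the matrix
\[
\begin{pmatrix}-\lambda_\ell&2\lambda_\ell/\kappa\\2&2-\lambda_\ell\end{pmatrix},\qquad\text{with determinant }\lambda_\ell\Big(\lambda_\ell-2-\frac4\kappa\Big).
\]
The determinant is nonzero because $2<2+4/\kappa<6$. Since also $\mathcal J\theta=0$, we find
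\[
\ker\mathcal J=\{X\theta:X\in\R I\oplus\mathfrak{so}(3)\},
\]
which is the tangent space to the orbit of $\theta$ under $\mathcal G$.

Choose $\gamma\in(0,1)$ so small that, for every nonzero eigenvalue $\nu$ of $\mathcal J$, the roots of $\zeta^2-(2\beta+1)\zeta+\nu=0$ satisfy $|\operatorname{Re}\zeta|>\gamma$. Let $Z_k:=(k-1,k+1)\times\Sp$. Expansion in eigenfunctions shows that a solution of \eqref{eq:linear} on $\R\times\Sp$ with $\|\pphi\|_{L^2(Z_k)}\le Ce^{\gamma|k|}$ for all $k\in\mathbb Z$ is independent of $t$ and belongs to $\ker\mathcal J$.

\medskip\emph{Step 2: Best fits.}
For integers $k\ge k_0$, with $k_0$ large, let $A_k\in\mathcal G$ minimize $\|A\vv-\theta\|_{L^2(Z_k)}$, and call the minimum $\delta_k$. Since all tangent maps are hedgehogs, $A_k\vv(k+\cdot,\cdot)\to\theta$ in $C^2_\loc(\R\times\Sp)$. In particular, $\delta_k\to0$. Comparison on $Z_k\cap Z_{k+1}$ and the first-order condition for $A_k$ give
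\begin{equation}\label{eq:fit}
|A_{k+1}A_k^{-1}-I|\le C(\delta_k+\delta_{k+1}),\qquad\int_{Z_k}(A_k\vv-\theta)\cdot XA_k\vv=0
\end{equation}
for all $X\in\R I\oplus\mathfrak{so}(3)$.

\medskip\emph{Step 3: Decay.}
We claim that $\delta_k\le Ce^{-\gamma k}$. Otherwise, $e^{\gamma l_j}\delta_{l_j}\to\infty$ along some sequence $l_j$. Let $k_j\ge k_0$ maximize $k\mapsto\delta_ke^{-\gamma|k-l_j|}$. Then
\[
\delta_k\le\delta_{k_j}e^{\gamma|k-k_j|}\quad\text{for all }k\ge k_0,\qquad e^{\gamma k_j}\delta_{k_j}\ge e^{\gamma l_j}\delta_{l_j}\to\infty .
\]
In particular, $k_j\to\infty$ and $e^{-2k_j}=o(\delta_{k_j})$. Define $\pphi_j:=(A_{k_j}\vv(k_j+\cdot,\cdot)-\theta)/\delta_{k_j}$. By \eqref{eq:fit},
\[
\limsup_{j\to\infty}\|\pphi_j\|_{L^2(Z_k)}\le Ce^{\gamma|k|}\qquad\text{for every }k\in\mathbb Z,
\]
with $C$ independent of $k$. Subtracting the equation for $\theta$ from \eqref{eq:cylinder} shows that $\pphi_j$ solves a linear elliptic system. Its coefficients converge locally uniformly to those of \eqref{eq:linear}, and its right-hand side tends to zero. A subsequence thus converges in $C^1_\loc$ to a solution $\pphi$ of \eqref{eq:linear} with $\|\pphi\|_{L^2(Z_0)}=1$. Step~1 gives $\pphi\in\ker\mathcal J$, whereas \eqref{eq:fit} shows that $\pphi$ is orthogonal to $\ker\mathcal J$ in $L^2(Z_0)$. This contradiction proves the claim.

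By \eqref{eq:fit}, the matrices $A_k$ converge to some $A\in\mathcal G$ at the rate $e^{-\gamma k}$. Interior estimates then give $\|A\vv-\theta\|_{C^1(Z_k)}\le Ce^{-\gamma k}$. This is \eqref{eq:expansion} with $cR=A^{-1}$. Uniqueness of $c$ and $R$ is clear from \eqref{eq:expansion}.
\end{proof}

\subsection{Examples of minimizing cones}

The following lemma is Lin's argument for $x/|x|$ \cite{Lin87}, with a different weight in front of the null Lagrangian.

\begin{lemma}[minimality of hedgehogs]\label{lem:hedgehog}
Hedgehogs are $0$-minimizers in $\R^3$.
\end{lemma}

\begin{proof}
It suffices to consider $\hh$. The integral of $\mathcal N(\vv):=(\dv\vv)^2-\tr((\nabla\vv)^2)$ depends only on the boundary values of $\vv\in H^1$. Almost everywhere on $\{\vv=0\}$, we have $F(\vv)=\mathcal N(\vv)=0$. At a point where $\vv\ne0$, choose an orthonormal basis whose third vector is $\vv/|\vv|$, and write
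\[
\nabla\vv=\begin{pmatrix}mI+A&b\\q^\top&p\end{pmatrix},\qquad A\in\R^{2\times2},\quad\tr A=0 .
\]
Then $\nabla|\vv|=(q,p)$ and $\mathcal N(\vv)=2m^2+4mp-\tr A^2-2q\cdot b$. Using $\kappa\beta(\beta+1)=2$, we get
\[
F(\vv)-\frac{\mathcal N(\vv)}{1+\beta}=\kappa(p-\beta m)^2+|A|^2+\frac{\tr A^2}{1+\beta}+|b|^2+\kappa|q|^2+\frac{2q\cdot b}{1+\beta}\ge0 .
\]
For $\vv=\hh$ we have $A=0$, $b=q=0$, and $p=\beta m$, so equality holds.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:small}{\rm(ii)}]
We perturb harmonic polynomials, which are the homogeneous minimizers for $\kappa=1$. Let $\lambda_\ell=\ell(\ell+1)$.

\medskip\emph{Step 1: Selection of a polynomial.}
Let $\YY:\Sp\to\mathbb C=\R^2$ be a positive multiple of $(\theta_1+i\theta_2)^\ell$, and let $Z$ be a zonal harmonic of degree $\ell$, both of unit $L^2$-norm. For $0<\tau<1$, set
\[
\uu_\tau:=(\sqrt{1-\tau}\,\YY,\sqrt\tau\,Z)=\sigma_\tau\nn_\tau,\qquad V_\tau:=|\nabla\nn_\tau|^2,\qquad I(\tau):=\int_{\Sp}|\nabla\sigma_\tau|^2 .
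\]
We have $\sigma_\tau>0$, because $\YY$ vanishes only at the poles, where $Z\ne0$. Only the poles are mapped to the poles by $\nn_\tau$, each with local degree $\pm\ell$. Since $Z$ has the parity of $\ell$, the degree of $\nn_\tau$ is $\pm\ell$ for odd $\ell$ and $0$ for even $\ell$.

The function $\rho_\tau:=\sigma_\tau^2$ is affine in $\tau$, with $\partial_\tau\rho_\tau=Z^2-|\YY|^2$. Differentiating $I=\int|\nabla\rho_\tau|^2/(4\rho_\tau)$ and using $\Delta\sigma_\tau=(V_\tau-\lambda_\ell)\sigma_\tau$, we find
\[
I=\lambda_\ell-\int\rho_\tau V_\tau,\qquad I'=\int(|\YY|^2-Z^2)V_\tau,\qquad I''=\frac12\int\rho_\tau\Big|\nabla\frac{\partial_\tau\rho_\tau}{\rho_\tau}\Big|^2>0 .
\]
As $\tau\to0$, the integral $\int|\YY|^2V_\tau\le\lambda_\ell/(1-\tau)$ stays bounded. On the other hand, $V_\tau\to\ell^2/(1-\theta_3^2)$ away from the poles, so $\int Z^2V_\tau\to\infty$ by Fatou's lemma. Hence $I'<0$ near $0$. Moreover, $I<\lambda_\ell$ on $(0,1)$, while $\liminf_{\tau\to1}I\ge\int|\nabla|Z||^2=\lambda_\ell$. Thus there exists $\tau_*\in(0,1)$ with $I'(\tau_*)=0$.

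\medskip\emph{Step 2: Solving the equations.}
Let $\eps:=\kappa-1$. For a nonvanishing map $\uu=\sigma\nn$ on $\Sp$, system \eqref{eq:sphere} is equivalent to
\[
-\Delta\uu-\eps(\Delta|\uu|)\,\uu/|\uu|=\lambda\uu .
\]
We work with maps that commute with the reflection of the second coordinate and turn a rotation by $\phi$ about the third axis into the rotation by $\ell\phi$. The equation respects these symmetries. In this class, the kernel $\mathcal K$ of $\Delta+\lambda_\ell$ is spanned by $(\YY,0)$ and $(0,Z)$, hence by $\uu_\tau$ and $\partial_\tau\uu_\tau$.

We seek $\uu=\uu_\tau+\eps\ww$ and $\lambda=\lambda_\ell+\eps l$, with $\ww\in C^{2,1/2}$ orthogonal to $\mathcal K$. After division by $\eps$, the equation reads
\begin{equation}\label{eq:LS}
-(\Delta+\lambda_\ell)\ww-(\Delta|\uu|)\,\uu/|\uu|-l\uu=0 .
\end{equation}
For $\eps=0$, the $L^2$-products of the left-hand side with $\uu_\tau$ and $\partial_\tau\uu_\tau$ are $I(\tau)-l$ and $I'(\tau)/2$. Therefore \eqref{eq:LS} has a solution with $\eps=0$, $\tau=\tau_*$, and $l=I(\tau_*)$. Since $I''(\tau_*)>0$, the derivative with respect to $(\tau,l,\ww)$ at this solution is an isomorphism onto the symmetric maps in $C^{0,1/2}$. The implicit function theorem gives solutions for small $\eps>0$, with $\uu\to\uu_{\tau_*}$ in $C^2$ and $\lambda\to\lambda_\ell$ as $\eps\to0$. Define $\alpha>0$ by $\kappa\alpha(\alpha+1)=\lambda$, and set $\UU(r\theta):=r^\alpha\uu(\theta)$. Then $\alpha\to\ell$, and $\UU$ has the degree of $\nn_{\tau_*}$.

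\medskip\emph{Step 3: Minimality.}
The map $\UU$ solves \eqref{eq:EL} and \eqref{eq:ELu} with $\psi=0$. Since $\alpha>1$, the equations for $\UU$ and $|\UU|$ hold weakly across the origin. Let $\pphi=\vv-\UU\in H^1$ have compact support, and set $\eta:=|\vv|-|\UU|$. Expand the squares, use these two equations, and note that $2(|\UU||\vv|-\UU\cdot\vv)=|\pphi|^2-\eta^2$. This gives
\[
\int\big(F(\vv)-F(\UU)\big)=\int\big(|\nabla\pphi|^2+(\kappa-1)|\nabla\eta|^2\big)-(1-\kappa^{-1})\int|\nabla\nn|^2\big(|\pphi|^2-\eta^2\big).
\]
As $|x|^2|\nabla\nn|^2$ is bounded uniformly in $\eps$, we have $(1-\kappa^{-1})|\nabla\nn|^2\le1/(4|x|^2)$ for small $\eps$. The right-hand side is then nonnegative by the classical Hardy inequality.
\end{proof}

\subsection{Regularity and interpolation}

\begin{proof}[\bf Proof of Theorem~\ref{thm:regularity}]
The bound $\alpha(x_0)\ge\beta$ follows from \eqref{eq:least}. By Proposition~\ref{prop:tangent}(ii), for small $r$ the maps $\uu(x_0+r\,\cdot)/\mu(r)$ are bounded in $C^2$ and bounded away from zero on $B_2\setminus B_{1/2}$. Hence
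\[
|\nabla^js|+|\nabla^j\uu|\le C\mu(r)r^{-j}\qquad\text{on }\partial B_r(x_0),\quad j=0,1,2 .
\]
Proposition~\ref{prop:tangent}(i) now gives \eqref{eq:pointwise}. Since $\Sigma$ is discrete and $\uu$ is $C^2$ elsewhere, the stated regularity follows. Sharpness is a consequence of Lemma~\ref{lem:hedgehog}.
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{cor:fem}]
There are finitely many defects in $\overline{\Omega'}$. On the elements within distance $h$ of a defect, \eqref{eq:pointwise} and an inverse estimate bound the squared error by $Ch^{1+2\beta}$. On the remaining elements, \eqref{eq:pointwise} and the usual interpolation estimate bound it by
\[
Ch^2\Big(1+\int_h^1r^{2\beta-2}\,dr\Big).
\]
This proves the upper bounds.

Now let $\kappa\ge8/3$, so that $\beta\le1/2$ and \eqref{eq:expansion} holds at a defect $x_0$ in the interior of $\Omega'$. Then $\nabla\uu\notin L^6(\Omega')$, whence $\uu\notin H^2(\Omega')$. For small $h$, some element lies in $\{h\le|x-x_0|\le3h\}$, and it contains a ball of radius comparable to $h$. The map $\hh$ is not affine on any ball. By homogeneity and compactness, the $L^2$-distance of $\nabla\hh(\cdot-x_0)$ from the constants on this ball is at least $C^{-1}h^{1/2+\beta}$. The remainder in \eqref{eq:expansion} contributes only $O(h^{1/2+\beta+\gamma})$, and the lower bound follows.
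\end{proof}

\end{document}
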